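\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\FF{{\mathbb F}}
\def\Ad{{\mathbf A}}
\def\eps{\varepsilon}
\def\rho{\varrho}
\def\phi{\varphi}
\def\dd{\,{\mathrm d}}
\def\zz{{\mathfrak z}}
\def\bb{{\mathfrak b}}
\def\cc{{\mathfrak c}}
\def\sP{{\mathsf P}}
\def\sQ{{\mathsf Q}}
\def\sD{{\mathsf D}}
\def\sH{{\mathsf H}}
\def\OO{{\mathcal O}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[Projective space blown up along a curve]{The Manin--Peyre formula for projective space blown up along a curve}
\author{Claude}
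\date{Autonomous unpublished manuscript}

\begin{abstract}
The conjectures of Manin and Peyre, with a thin exceptional set, are established for the blow-up of projective space along any curve of genus at least two that is embedded by a complete linear system of large degree, and for the smooth Fano varieties obtained from these blow-ups by flips. The proof uses the recent zero-free half-plane for Dedekind zeta functions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
Blomer, Br\"udern and Salberger \cite{BBS} verified the conjectures of Manin \cite{FMT} and Peyre \cite{Pe1,Pe2} for the biprojective threefold $x_1y_2y_3+x_2y_1y_3+x_3y_1y_2=0$, and called for more examples of higher dimension. Their threefold has many symmetries. Here we study a classical construction that preserves rationality but leaves only finitely many automorphisms: the blow-up of projective space along a curve of higher genus.

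Let $C$ be a smooth, projective, geometrically integral curve of genus $g\ge2$ over $\QQ$, with canonical bundle $\omega$. Let $\Lambda$ be a line bundle of large degree $d$ on $C$, and put
\[ a=d+g-1,\qquad n=d-2g+2. \]
The sections of $\omega\otimes\Lambda$ embed $C$ in $\PP^{a-1}$, and every embedding by a complete linear system of large degree has this form. Let $X_1$ be the blow-up of $\PP^{a-1}$ along $C$. If the integral quadratic forms $q_j$ generate the ideal of $C$, then an anticanonical height on $X_1$ is given, for primitive $\xi\in\ZZ^a$ off the curve, by
\[ H(\xi)=|\xi|^{6-a}\Big(\frac{\max_j|q_j(\xi)|}{\gcd_j q_j(\xi)}\Big)^{a-3}. \]

Thaddeus \cite{Th}, following Bertram \cite{Be}, showed that $X_1$ is the first term in a sequence of flips. For $1\le i<d/2$, let $X_i$ be the moduli space of pairs $(E,s)$, where $E$ is a bundle of rank two and determinant $\Lambda$ with no line subbundle of degree $\ge d-i$, and $s$ is a non-zero section with at most $i$ zeros. The $X_i$ are smooth projective varieties of dimension $a-1$ and Picard rank two, and they are isomorphic in codimension one. When $3\nmid a$, the variety $X_{\lfloor a/3\rfloor}$ is a \emph{Fano variety}.

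Let $\mathcal T\subset X_i(\QQ)$ consist of the pairs for which $s$ has a zero, or $E$ is not stable, or $E$ has a line subbundle over $\QQ$ of degree at least $(d-g+1)/2$. This set is thin, see Section \ref{geometry}.

\begin{thm}\label{main}
For each $g\ge2$ there is a number $d_0(g)$ with the following property. Let $d\ge d_0(g)$ and $1\le i<a/3$. Let $H$ be the height attached to an adelic metric on the anticanonical bundle of $X=X_i$, and let $\tau_H(X)$ be Peyre's Tamagawa number. Then
\[ \#\{P\in X(\QQ)\setminus\mathcal T: H(P)\le B\}\sim\frac{d}{(d+g-1)(d-2g+2)}\,\tau_H(X)\,B\log B. \]
\end{thm}

We check in Section \ref{geometry} that this is Peyre's prediction. Thus every curve of genus at least two gives rise to infinitely many smooth Fano varieties for which the conjecture holds. The proof has one deep analytic input.

\begin{thm}[Liu {\cite[Corollary 19.2]{Li}}]\label{liu}
There is an absolute constant $\sigma_0<1$ such that no Dedekind zeta function vanishes in the half-plane $\mathrm{Re}\,s>\sigma_0$.
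\end{thm}

This extends the quasi-Riemann hypothesis of \cite{OA}. Both papers are recent preprints, and we use Theorem \ref{liu} as a black box, in Section \ref{smallbad} only. Our $d_0(g)$ is large, so the theorem says nothing about threefolds, and we obtain no error term.

When the centre of a blow-up of projective space lies in a hyperplane, a vector group acts, and the asymptotic formula is due to Chambert-Loir and Tschinkel \cite{CLT}. Group actions are also present in the spherical varieties of \cite{BBDG}, which continues \cite{BBS}, and they underlie the very general results of Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT}. The circle method requires a variety defined by few equations in many variables. Among the examples outside these two classes, the quadric bundle of Browning and Heath-Brown \cite{BHB} is closest in spirit to our work, because there too one uses two fibrations in complementary ranges. We know of no earlier asymptotic formula for the anticanonical height on the blow-up of projective space along a non-degenerate curve of genus at least two.

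\subsection{The methods}
Write $X=X_i$. The group $\Pic X$ is freely generated by the hyperplane class $\sH$ and the divisor $\sD$ on which $s$ has a zero. On $X_1$, the latter is the exceptional divisor, and $-K_X=a\sH-(a-3)\sD$. Let $x(P)$ and $2\rho(P)$ be logarithmic heights for $\sD$ and $\sD-\sH$. Throughout, we put
\begin{equation}\label{coord}
 w=x-d\rho,\qquad \kappa=3x-2a\rho=3w+n\rho.
\end{equation}
Then $\kappa(P)$ is a logarithmic anticanonical height. Let $\tau$ be the corresponding Tamagawa measure on $X(\Ad)$. We deduce Theorem \ref{main} from the following instance of Peyre's ``all the heights'' principle \cite{Pe3}.

\begin{prop}\label{boxes}
Let $d$ and $i$ be as in Theorem \ref{main}.

{\rm (a)} The number of $P\in X(\QQ)\setminus\mathcal T$ with $|x(P)-x|\le1$ and $|\rho(P)-\rho|\le1$ is $O(e^\kappa)$. It is zero unless $x$ and $w$ exceed a certain negative constant.

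{\rm (b)} Let $f\in C(X(\Ad))$ and $\psi\in C_c(\RR^2)$. Then, as $\min(x,w)\to\infty$,
\[ e^{-\kappa}\sum_{P\in X(\QQ)\setminus\mathcal T}f(P)\,\psi\big(x(P)-x,\rho(P)-\rho\big)\longrightarrow \int f\dd\tau\int_{\RR^2}\psi(u,v)e^{3u-2av}\,2\dd u\dd v. \]
\end{prop}

There are two ways to turn this into a lattice point problem. A point $P$ determines a finite subscheme $Z$ of an integral model of $C$, namely the zero scheme of $s$, and $Z$ has size about $e^x$. For fixed $Z$ the extension classes $\xi$ of $E$ form a lattice. This lattice has many points in the relevant region when $x>2(d+g-1)\rho$. Alternatively, for fixed $E$ the sections $s$ form a lattice, and this one has many points when $x<2(d-g+1)\rho$.

Two difficulties arise. First, the gap between these ranges holds a positive proportion of the points, and in the gap the typical lattice of either kind contributes nothing. Secondly, the count by sections is useless without a count of the bundles $E$.

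We resolve both by carrying the first method across the gap. After Poisson summation, the sum over $Z$ at a non-zero frequency $h$ is governed by the Dedekind zeta functions of the zeros of $h$. Breuillard and Varj\'u \cite{BV} used zeta functions of random polynomials in a related way. Theorem \ref{liu} evaluates these sums, but the poles contribute individual terms whose total size far exceeds the main term. We show that they cancel by an extrapolation: their sum is a polynomial in $\log|Z|$, and it must be small for small $Z$, where there is nothing to count.

Once the gap is crossed, the same estimate shows that almost all lattices of sections are well rounded. The count for large sections then follows by rescaling $s$, and the bundles never have to be counted separately.

\medskip

{\em Notation}. We always assume that $d$ is large in terms of $g$. Implicit constants may depend on $C$, $\Lambda$, the metrics, any fixed test functions and the arbitrarily small number $\eps>0$. Tensor products with line bundles are written as products. For a finite scheme $Z$ we put $|Z|=\#\OO_Z$.

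\section{Auxiliary tools}

\subsection{Lattices}
A \emph{norm} on a $\QQ$-vector space $W$ of bounded dimension consists of a lattice in $W$ and a Euclidean norm on $W_\RR$. It induces local norms $\|\cdot\|_v$. A vector is \emph{bounded} if its denominator and its length are $O(1)$. Two norms are \emph{equivalent} if the identity is bounded in both directions. Let $e^{-\deg W}$ be the covolume, let $\lambda_j$ be the successive minima, and let $|W|_\rho$ be the number of lattice vectors of length at most $e^\rho$. Put $|W|=|W|_0$. Then
\begin{equation}\label{mink}
 |W|_\rho\asymp\prod_j\max(1,e^\rho/\lambda_j),\qquad \prod_j\lambda_j\asymp e^{-\deg W}.
\end{equation}
Let $W'$ be the same space with a larger norm, and let $U$, $U'$ be one subspace with the two induced norms. The bounded vectors of $W$ lie in $O(|W|/|U|)$ cosets of $U$, and each coset contains $O(|U'|)$ bounded vectors of $W'$. Hence
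\begin{equation}\label{coset}
 |W'|/|W|\ll|U'|/|U|.
\end{equation}

We also need the sieve of Ekedahl and Poonen \cite{Ek,Po} with some uniformity.

\begin{lem}\label{sieve}
Consider $O(1)$ forms $f_j\in\ZZ[y_1,\dots,y_n]$ of the same bounded degree, with coefficients at most $e^{O(w)}$ and no common factor of positive degree. Let $\log Y\gg w$, $Y\le Y_l\le Y^{O(1)}$ and $M\gg w$. Suppose that no prime $p>M$ divides all the coefficients. Then, as $w\to\infty$, there are only $o(Y_1\cdots Y_n)$ integer vectors with $|y_l|\le Y_l$ for which some prime $p>M$ divides all $f_j(y)$.
\end{lem}

\begin{proof}
Having a common factor is a closed condition on the coefficients. The forms therefore remain coprime modulo $p$, unless $p$ divides a certain non-zero integer of size $e^{O(w)}$. The common zeros modulo $p$ have density $O(p^{-2})$ in the first case and $O(p^{-1})$ in the second. So the primes $M<p\le Y$ account for a proportion $O(1/M+w/(M\log M))$.

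We claim that the primes $p>\max(M,Y)$ account for a proportion $O(1/Y)$. We prove this by induction on $n$, allowing inhomogeneous polynomials with coefficients $Y^{O(1)}$. By Cramer's rule, the ideal of the $f_j$ contains a non-zero polynomial $f_0$ in $y'=(y_1,\dots,y_{n-1})$, of bounded degree and with coefficients $Y^{O(1)}$. We may discard the $y'$ with $f_0(y')=0$. For any other $y'$ there are $O(1)$ possible primes $p$. Each of them excludes all but a proportion $O(1/Y)$ of the $y_n$, unless all $f_j(y',\cdot)$ vanish identically modulo $p$. In that case we apply the induction hypothesis to the coefficients of the $f_j$ as polynomials in $y_n$.
\end{proof}

\subsection{Pairs}\label{pairs}
The facts on $X_i$ stated in the introduction, and the existence of a universal pair, are in \cite{Th}. The constructions are defined over $\QQ$. Let $T\to X$ be the $\mathbb G_m$-torsor of triples $(E,\delta,s)$, where $\delta$ is an isomorphism $\det E\cong\Lambda$. If $s$ has no zeros, the triple is an extension of $\Lambda$ by $\OO$. Hence the part of $T$ outside $\sD$ is an open subset of $\Ext^1(\Lambda,\OO)=H^0(\omega\Lambda)^*$, and we denote points of $T$ by $\xi$. Replacing $s$ by $cs$ multiplies $\xi$ by $c^{-2}$.

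Choose a compact set $\Omega=\prod_v\Omega_v\subset T(\Ad)$ as follows. The set $\Omega_p$ is open and meets each fibre in one $\ZZ_p^\times$-orbit. The set $\Omega_\infty$ is semialgebraic and meets each fibre in two opposite points. Every $P\in X(\QQ)$ has two lifts $\pm\xi\in T(\QQ)$ lying in all $\Omega_p$, and we define $\rho(P)$ by $e^{2\rho(P)}\xi\in\Omega_\infty$. On $X_1$, this lift is essentially a primitive vector divided by $\gcd_jq_j$, so $2\rho$ is indeed a height for $\sD-\sH$. We write $x(P)=\sum_vx_v(P)$, with a semialgebraic metric at infinity. A change of metrics alters the heights by continuous functions on $X(\Ad)$, so it suffices to prove Proposition \ref{boxes} for these choices.

\subsection{Models}\label{models}
A \emph{bounded family} consists of a quasi-projective $\QQ$-scheme $\Pi$, a coherent sheaf on $\Pi\times C$ that is flat over $\Pi$, and a compact subset of $\Pi(\Ad)$. A \emph{model} of a sheaf $F$ on $C$ is an isomorphism of $F\otimes\Ad$ with the fibre at a point of this compact set. We call the model \emph{invertible} if the family is a family of line bundles. Fixed line bundles such as $\omega$ and $\Lambda$ carry constant models.

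Only finitely many bounded families will occur. Let $S\ni\infty$ be a finite set of places outside which all of them have good reduction, and let $\mathcal C$ be the resulting smooth model of $C$. At a prime $p\notin S$, a model is a sheaf on $\mathc C\otimes\ZZ_p$. We constantly use the following principle. Once adelic metrics are chosen, a map of vector bundles on $\Pi$ is bounded on any compact subset of $\Pi(\Ad)$, and it is bounded below there if it is injective on all fibres.

Fix a sufficiently ample line bundle $A$. Put $W_F=H^0(FA)$, and let $N_F$ be the kernel of $W_F\otimes A^{-1}\to F$. The complex
\begin{equation}\label{complex}
 \partial:\Hom(W_F,W_G)\longrightarrow\Hom(N_F,G)
\end{equation}
has cohomology $\Hom(F,G)$ and $\Ext^1(F,G)$, and in families its terms are vector bundles. Models of $F$ and $G$ therefore give norms on both terms and on both cohomology groups. Up to equivalence, these depend only on the norms on $W_F$ and $W_G$. Let $\chi(F,G)$ be the degree of the first term minus that of the second, and put $\chi(F)=\chi(\OO,F)$.

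Since exact sequences and Serre duality exist in families, $\chi$ is additive in each argument up to $O(1)$, we have $\chi(F,G)=\chi(G,F\omega)+O(1)$, and the norms on $\Ext^1(F,G)$ and $\Hom(G,F\omega)$ are dual up to equivalence. Since $\partial$ is bounded,
\begin{equation}\label{degH0}
 \deg H^0(F)\ge\chi(F)-O(1)\quad\text{if }H^1(F)=0.
\end{equation}

Let $L$ be a line bundle with an invertible model. Let $(2g-2)\gamma(L)$ be the degree of the normed line $\langle L,\omega\rangle$ given by the Deligne pairing \cite{De}. Let $\nu(L)$ be the class of $L-\frac{\deg L}{2g-2}\omega$ in the Mordell--Weil group of the Jacobian, tensored with $\RR$. Up to an automorphism of $L$ and equivalence, the model is determined by the integer part of $\gamma(L)$. In families, $\det R\Gamma(L)^2$ is isomorphic to $\langle L,L\omega^{-1}\rangle$ up to a constant line, and in degree zero the pairing computes minus the N\'eron--Tate height $|\nu|^2$. Hence
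\begin{equation}\label{RR}
 \chi(L)=(\deg L+1-g)\gamma(L)-\tfrac12|\nu(L)|^2+O(1).
\end{equation}
The divisor of a non-zero section $f$ has $\omega$-height
\begin{equation}\label{divheight}
 (2g-2)\Big(\gamma(L)+\sum_v\log\|f\|_v\Big)+O(1).
\end{equation}
This is bounded below, so
\begin{equation}\label{sections}
 \lambda_1(H^0(L))\gg e^{-\gamma(L)},\qquad |H^0(L)|_\rho\ll\max\big(1,e^{\gamma(L)+\rho}\big)^{h^0(L)}.
\end{equation}

Models of a bundle $(E,\delta)$ of rank two are always taken in the universal family over $\Omega\subset T(\Ad)$, compatibly with $\delta$. To count them, divide the space of Euclidean norms on $W_E\otimes\RR$ into semialgebraic pieces of bounded complexity and bounded diameter, so that a set of bounded diameter meets $O(1)$ pieces. A \emph{cell} $\cc$ consists of an isomorphism class $(E,\delta)$ with $E$ stable, a lattice in $W_E$ and one of these pieces, provided that they come from some model. We choose one such model for each cell and put $w(\cc)=-\chi(E)$.

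A point $P\notin\mathcal T$, with a choice of the lift $\xi$, provides a model of its own bundle $E$. Here we use the point $\xi$ at the finite places and $e^{2\rho(P)}\xi$ at infinity. In this model $\|s\|_\infty\asymp e^{\rho(P)}$.

\subsection{Subbundles and zero schemes}\label{sub}
Let $\cc$ be a cell, and let $G\subset E$ be a line subbundle over $\QQ$ of degree $t\ge0$. Put
\[ \sigma=d-2t>0,\qquad b=a-2t,\qquad \gamma=\gamma(G),\qquad \nu=\nu(G)-\tfrac12\nu(\Lambda). \]
The relative Quot scheme is projective over $T$. It therefore provides an invertible model of $G$ and a model of $F=E/G$. As a sheaf on $C$, the quotient $F$ equals $F^\circ=\Lambda G^{-1}$. However, $F^\circ$ has an invertible model, whereas the family containing $F$ has fibres with torsion. We describe the difference place by place.

At $p\notin S$ we have $F=I_ZF^\circ$ for a finite subscheme $Z$ of $\mathcal C\otimes\ZZ_p$ whose reduction is a divisor of degree at most $d$. We call any such $Z$ a \emph{zero scheme at $p$}, of \emph{size} $|Z|$. It is \emph{cyclic} if $\OO_Z\cong\ZZ/p^l$ for some $l\ge0$.

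Now let $v\in S$. Locally on the parameter space, choose a surjection $E\to M_0$ that is non-zero on $G$, where $M_0$ is a fixed line bundle with $d+2g\le\deg M_0\le2d$. Let $M_1$ be its kernel, and let $\Delta$ be the divisor of $G\to M_0$. In the whole family there are exact sequences
\begin{equation}\label{two}
 0\to M_1\to F\to M_0|_\Delta\to0,\qquad 0\to M_1\to F^\circ\to F^\circ|_\Delta\to0.
\end{equation}
On the last terms, the map $F\to F^\circ$ induces multiplication by a bounded element $\sQ\in\OO_\Delta$. For $\Delta$ near a given divisor we have $\OO_\Delta=\prod_jk_j[u]/(\sP_j)$. Here the $k_j$ are the residue fields of the points of that divisor, $u$ is a coordinate on a small disc around each point, and $\sP_j$ is a monic polynomial with roots near $0$. By compactness, finitely many such charts suffice.

We represent $\sQ$ by polynomials $\sQ_j$ with $\deg\sQ_j<\deg\sP_j$, and call $(\sP,\sQ)$ a \emph{zero scheme at $v$}. Its \emph{size} is $Y=\prod_j|\Res(\sP_j,\sQ_j)|_{k_j}^{-1}$. The map $F\to F^\circ\oplus M_0|_\Delta$ is injective on all fibres. So the norm of a section $f$ of any twist of $F$ is equivalent to
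\begin{equation}\label{znorm}
 \|f\|_v+\|f/\sQ\bmod\sP\|\asymp\|f\|_v+\inf\{\|f_1\|+\|f_2\|: f=f_1\sP+f_2\sQ\}.
\end{equation}
Here $\|f\|_v$ refers to $F^\circ$, and $f_1,f_2$ are analytic functions on the discs, with the supremum norm. The equivalence of the two expressions follows from Weierstrass division.

Consider the pairs $(\sP+\sQ r_1,\sQ+\sQ r_2)$, where $r_1,r_2\in\OO_\Delta$ are small and the products are reduced modulo $\sP$. They form a neighbourhood of $(\sP,\sQ)$ of volume $\asymp Y^{-2}$, on which the norms \eqref{znorm}, and hence the sizes, are comparable. Choose a maximal set of zero schemes at $v$ with disjoint neighbourhoods. Every zero scheme at $v$ is equivalent to one of these, and from now on we count only these representatives.

A \emph{zero scheme} $\zz$ is a collection of zero schemes at all places, almost all empty. Let $z(\zz)\ge-O(1)$ be the sum of the logarithms of the local sizes. The scheme $\zz$ defines a norm on the sections of any line bundle with an invertible model. We say that a section \emph{vanishes on $\zz$} if it is bounded in this norm.

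By \eqref{two}, replacing $F^\circ$ by $F$ in either argument of $\chi$, against a line bundle, subtracts $z=z(\zz)$. Hence \eqref{RR} gives
\begin{equation}\label{numerics}
 w(\cc)=\sigma\gamma+|\nu|^2+z+O(1),\qquad -\chi(F,G)=z+2|\nu|^2+2b\gamma+O(1).
\end{equation}
For the model provided by a point $P$ and the subbundle $G=\OO s$, we have $\gamma=-\rho(P)+O(1)$. We also have $z=x(P)+O(1)$, because the resultant is a local equation for $\sD$. Thus $-\chi(E)=w(P)+O(1)$. This reflects the isomorphism $\det R\Gamma(E)\cong\OO(-\sD)$ on $T$. If we transport the metric along this isomorphism, the relation becomes exact.

Let $V=H^0(\omega\Lambda G^{-2})$, a space of dimension $b$, and let $V_\zz$ be $V$ with the norm defined by $\zz$. Then $\Ext^1(F,G)$ is dual to $V_\zz$.

\begin{lem}\label{ext}
Fix $G$ with its model, and fix $\zz$. If a cell induces these data, then its extension class $\xi\in V_\zz^*$ is bounded. A given $\xi$ arises from $O(e^{-\chi(F,G)+\deg V_\zz})$ cells.
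\end{lem}

\begin{proof}
At each place choose a bounded splitting $W_F\to W_E$. It gives a bounded element of $\Hom(N_F,G)$ that represents $\xi$, and this proves the first claim.

The class $\xi$ determines $(E,\delta)$. The norm on $W_E$ is determined, up to equivalence, by the splitting modulo the adelic unit ball of $\Hom(W_F,W_G)$. The splittings that give a bounded cocycle lie in a translate of the inverse image under $\partial$ of a bounded set. Since $\deg F>\deg G$, the bounded map $\partial$ is injective. The number of unit balls needed to cover this inverse image is therefore of the order of its volume. By the definition of $\chi$, that volume is $\asymp e^{-\chi(F,G)-\deg\Ext^1(F,G)}$.
\end{proof}

\subsection{Counting zero schemes}
We use a formula of Lustig \cite{Lu}. For a regular local ring of dimension two whose residue field has $q$ elements, the ideals of finite index have the Dirichlet series
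\begin{equation}\label{lustig}
 \prod_{j\ge1}(1-q^{j-1-js})^{-1}.
\end{equation}

\begin{lem}\label{local}
{\rm (a)} The number of zero schemes at $v$ of size $\asymp Y$ is $O(Y^{1+\eps})$, uniformly in $v$.

{\rm (b)} Let $f$ be a section of a line bundle of degree $\mu$ with an invertible model, where $1\le\mu\le d$, and let $\|f\|_v=1/m\ll1$. The number of zero schemes in {\rm (a)} on which $f$ vanishes is
\[ \ll p_v\,Y^{1+\eps}(m^{3d}/Y)^{1/\mu^2}, \]
where $p_v=p$ if $v=p\notin S$, and $p_v=1$ if $v\in S$.
\end{lem}

\begin{proof}
First let $v=p\notin S$. At $s=1+\eps$, the product of \eqref{lustig} over the closed points of the fibre is bounded uniformly in $p$. This proves (a).

For (b), write each completed local ring as a power series ring in $u$ over an unramified extension of $\ZZ_p$. The substitutions $u\mapsto u+\alpha$ with $\alpha\in p\ZZ_p$ permute the zero schemes of a given size. Suppose that $f=mf_1$ vanishes on $Z$. The group $m\OO_Z$ has order at least $|Z|/m^d$. It is a quotient of $\OO/(f_1)$, so it has at most $\mu$ generators, and its exponent $p^l$ is at least $(|Z|/m^d)^{1/\mu}$.

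Work at a point where this exponent is attained. The power series $f_1(u+\alpha)$ in $\alpha$ has a unit coefficient in some degree at most $\mu$. There is a homomorphism $\OO/(I_Z:m)\to\ZZ/p^l$ that maps this unit to $1$. We apply it to $f_1(u+\alpha)$ and use the Weierstrass preparation theorem. It follows that $f(u+\alpha)\in I_Z$ holds for a proportion at most $\mu p^{1-l/\mu}$ of the $\alpha\in p\ZZ_p$. Summing over the orbits proves (b).

Now let $v\in S$. For fixed separable $\sP_j$, the map from the coefficients of $\sQ_j$ to its values at the roots of $\sP_j$ has Jacobian $|\disc\sP_j|^{1/2}$. So does the map from the roots of $\sP_j$ to its coefficients. Hence, over bounded sets,
\[ \iint|\Res(\sP_j,\sQ_j)|^{\eps-1}\dd\sQ_j\dd\sP_j\ll\int|\disc\sP_j|^{-1/2}\dd\sP_j\ll1. \]
The pairs $(\sP,\sQ)$ of size $\asymp Y$ therefore fill a volume $O(Y^{\eps-1})$. Dividing by $Y^{-2}$ gives (a).

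For (b), translations of $u$ by small $\alpha\in\QQ_v$ preserve volume and size. It again suffices to bound the measure of the set of $\alpha$ for which $f(u+\alpha)$ vanishes on $(\sP,\sQ)$, assuming that $f$ does. On $\OO_\Delta$, multiplication by a section of norm $1$ has corank at most $\mu$. By compactness, all but $\mu$ singular values of multiplication by $f$ are $\gg1/m$. Since $f/\sQ$ is bounded in $\OO_\Delta$, the same holds for $\sQ$. The product of the singular values of $\sQ$ is $\asymp1/Y$, so the least of them satisfies $\eta\ll(m^{2d}/Y)^{1/\mu}$.

There is then a linear form $\lambda$ of norm $1$ on $\OO_\Delta$ with $|\lambda(\sQ r)|\ll\eta\|r\|$. If $f(u+\alpha)$ vanishes on $(\sP,\sQ)$, we obtain $|\lambda(rf(u+\alpha))|\ll\eta$ for all $r$ in a bounded basis of $\OO_\Delta$. The derivatives $f,f',\dots,f^{(\mu)}$ have no common zero. So near any $\alpha$, one of these analytic functions of $\alpha$ has a derivative of order at most $\mu$ that is $\gg1/m$, while all of them are $O(1/m)$. The $\alpha$ in question therefore have measure $O((m\eta)^{1/\mu})$, as required.
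\end{proof}

\begin{lem}\label{global}
There are $O(e^{2z})$ zero schemes with $z(\zz)\le z$. A given non-zero bounded section $f$ vanishes on $O(e^{(1+\eps)z}m^\eps)$ of them, where $1/m=\prod_v\|f\|_v$.
\end{lem}

\begin{proof}
By \eqref{lustig} and the Weil bound, the Dirichlet series of the zero schemes outside $S$ is $\zeta(s-1)$ times a series that converges absolutely for $\mathrm{Re}\,s>3/2$. For the second claim, we take the product of \eqref{lustig} only over the points on the divisor of $f$. There are $O(1)$ such points in each fibre, except at the primes where $f$ vanishes identically. The product is therefore $O(m^\eps)$ at $s=1+\eps$. In both cases Lemma \ref{local}(a) handles the places in $S$.
\end{proof}

\section{An asymptotic formula}\label{heart}

\subsection{Statement}
Fix a line bundle $G$ of degree $0\le t<d/2$ with an invertible model, and keep the notation of Section \ref{sub}. Put
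\[ r=-\gamma,\qquad R=e^{2r},\qquad L=\omega\Lambda G^{-2}. \]
Then $V=H^0(L)$ and $|V|\ll\max(1,R)^b$.

Let $\mathcal Z$ be a set of zero schemes defined by local conditions, which for all but finitely many primes admit every cyclic scheme. For $\zz\in\mathcal Z$, let $\phi_\zz=\prod_v\phi_v$ be the following function on $V^*\otimes\Ad$. For $p\notin S$, the factor $\phi_p$ is the characteristic function of the lattice of $V_\zz^*$. For $v\in S$, the factor $\phi_v$ is a fixed non-negative smooth function of compact support, evaluated in orthonormal coordinates for $V_\zz^*$ at $v$. These coordinates depend only on the component of $\zz$ at $v$. We may enlarge $S$ here, taking $\zz$ empty at the new places.

With Fourier transforms normalised in the same coordinates, Poisson summation reads
\begin{equation}\label{poisson}
 e^{\deg V_\zz}\sum_{\xi\in V^*}\phi_\zz(\xi)=\sum_{h\in V}\widehat\phi_\zz(h).
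\end{equation}
For $p\notin S$, the function $\widehat\phi_p$ detects the condition that $h$ vanishes on $\zz$ at $p$. Given a non-negative $\beta\in C_c^\infty(\RR)$, put
\begin{equation}\label{theta}
 \Theta=\sum_{\zz\in\mathcal Z}\beta(z(\zz)-z)\Big(e^{\deg V_\zz}\sum_\xi\phi_\zz(\xi)-\widehat\phi_\zz(0)\Big).
\end{equation}
Lemma \ref{global} immediately gives
\begin{equation}\label{trivial}
 \Theta\ll e^{(1+\eps)z}\max(1,R)^{b+\eps}.
\end{equation}

To do better we must exclude some $\xi$. Fix a power $\mathcal M$ of $\omega$ with $d/4\le\deg\mathcal M\le d/3$. Call $\xi$ \emph{regular} if the map
\begin{equation}\label{hankel}
 H^0(\mathcal M)\longrightarrow H^0(L\mathcal M^{-1})^*,\qquad f\longmapsto\xi(f\,\cdot),
\end{equation}
is injective. If $f\ne0$ lies in the kernel, then $f:F\mathcal M^{-1}\to F$ lifts to $E$. So for $t\le g-1$, the class of every stable extension is regular. Let $\Theta^{\rm reg}$ denote \eqref{theta} with $\xi$ restricted to regular vectors.

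\begin{prop}\label{key}
Suppose that $t\le g-1$, $|\nu|^2\le r/5$ and $dr\le z\le4dr$. Then, as $r\to\infty$,
\[ \Theta^{\rm reg}=o(e^{2z})+O(e^zR^{b-2g}). \]
\end{prop}

\subsection{Preliminary steps}
We detect regularity at an auxiliary prime $\ell$ with $\log^2R\le\ell\le2\log^2R$. Restrict to zero schemes that are empty at $\ell$, and replace $\phi_\ell$ by the characteristic function of the integral $\xi$ for which \eqref{hankel} is injective modulo $\ell$.

A term $(\zz,\xi)$ with $\xi$ regular survives this change for all but $O(\log R)$ primes $\ell$, because a non-zero maximal minor of \eqref{hankel} has height $R^{O(1)}$. The irregular vectors modulo $\ell$ form a variety of bounded degree and of dimension less than $2\deg\mathcal M<b$. So the terms $\widehat\phi_\zz(0)$ change by $o(e^{2z})$ in total. After averaging over $\ell$, it suffices to prove, for the modified functions, that
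\begin{equation}\label{goal}
 \sum_{\zz}\beta(z(\zz)-z)\sum_{h\ne0}\widehat\phi_\zz(h)\ll e^zR^{b-2g}.
\end{equation}
The frequencies may now have denominator $\ell$, which costs only a factor $R^\eps$.

\begin{lem}\label{empty}
If $z(\zz)\le\frac d{10}\log R+O(1)$ and $R$ is large, then both sides of \eqref{poisson} vanish for the modified functions.
\end{lem}

\begin{proof}
With the norm defined by $\zz$, the space $H^0(\mathcal M)$ has degree at least $-z(\zz)-O(1)$. Its dimension is at least $d/5$. So it contains a lattice vector $f\ne0$ of length $O(R^{1/2})$. By \eqref{mink}, \eqref{RR} and \eqref{sections}, the space $H^0(L\mathcal M^{-1})$ is spanned by lattice vectors $f'$ of length
\[ \ll R^{-1}e^{2|\nu|^2+O(|\nu|)}\ll R^{-2/3}. \]
If $\phi_\zz(\xi)\ne0$, then $\xi(ff')$ has bounded denominator and is $O(R^{-1/6})$. It therefore vanishes for all $f'$, which contradicts regularity.
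\end{proof}

Fix $0<\delta_0<\min(\frac14,1-\sigma_0)$, and put
\[ \theta=\delta_0/200,\qquad J=(2g+2)/\theta,\qquad k=\lceil d/J\rceil. \]
Note that $\theta$ and $J$ do not depend on $d$. We split $\zz$ into two parts. The \emph{good part} $Z$ consists of the components at the primes $p\notin S$ where the size is at most $p^k$. The \emph{bad part} $\bb$ consists of all other components, and we put $Y(\bb)=e^{z(\bb)}$. There are $O(Y^{1/k})$ integers up to $Y$ that are $k$-full. So Lemma \ref{local}(a) gives
\begin{equation}\label{badcount}
 \#\{\bb:Y(\bb)\le Y\}\ll Y^{1+1/k+\eps}.
\end{equation}

\subsection{Small bad parts}\label{smallbad}
Fix $\bb$ with $Y(\bb)\le R^{\theta d}$, and fix $h\ne0$. Let $D_h(s)=\sum|Z|^{-s}$, where $Z$ runs over the good parts that are compatible with $\bb$ and on which $h$ vanishes.

By \eqref{divheight}, the divisor of $h$ has height $O(\log R_h)$, where $R_h=R(2+\|h\|_\infty)$. The residue fields $\QQ(Q)$ of its closed points $Q$ therefore have discriminant $R_h^{O(1)}$. Outside the primes dividing some non-zero integer of size $R_h^{O(1)}$, its support is \'etale, $h$ is non-zero modulo $p$, and all cyclic schemes of size at most $p^k$ are allowed.

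Consider such a prime $p$. At an $\FF_p$-point where $h$ has order $e$, there are $p^{j-\lceil j/e\rceil}$ cyclic schemes of size $p^j$ on which $h$ vanishes. By \eqref{lustig}, there are $O(p^{j-2})$ non-cyclic schemes of size $p^j$ on which $h$ vanishes. For $1\le j\le k$, the coefficient of $p^{-js}$ in $D_h(s)$ is thus
\[ p^{j-1}\,\#\{Q\in\mathcal C(\FF_p):\mathrm{ord}_Q\,h\ge j\}+O(p^{j-2}). \]
In the half-plane $\mathrm{Re}\,s\ge1-\delta_0/k$, the Euler factor at any other prime is $O(1)$ if $h\not\equiv0\bmod p$, and it is $O(p^{\delta_0+\eps})$ otherwise. Hence
\[ D_h(s)=D_h^*(s)\prod_{Q}\ \prod_{1\le j\le\min(k,\mathrm{ord}_Qh)}\zeta_{\QQ(Q)}(js-j+1), \]
where $D_h^*$ is holomorphic and $O(R_h^{1/2})$ in this half-plane.

The arguments of the zeta functions have real part at least $1-\delta_0>\sigma_0$. Theorem \ref{liu} and Littlewood's argument, by the theorems of Borel--Carath\'eodory and Hadamard, bound each of them by $(R_h(2+|s|))^\eps$ away from the pole. Mellin inversion now gives
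\[ e^{-y}\sum_Z\beta(\log|Z|-y)=\Pi_h(y)+O(R_he^{-\delta_0y/k}) \]
with a polynomial $\Pi_h$ of degree less than $\deg L$.

Multiply by $\widehat\phi_\bb(h)$ and sum over $h\ne0$. For $y\ge\frac d{40}\log R$ we have $e^{-\delta_0y/k}\le R^{-\delta_0J/80}=R^{-5g-5}$. In this range, therefore,
\begin{equation}\label{extrap}
 e^{-y}\sum_{Z}\beta(\log|Z|-y)\sum_{h\ne0}\widehat\phi_{\bb+Z}(h)=\Pi(y)+O(R^{b-5g-4+\eps}),
\end{equation}
where $Z$ now runs over all compatible good parts and $\Pi$ is a polynomial of bounded degree.

For $\frac d{40}\log R\le y\le\frac d{20}\log R$, Lemma \ref{empty} shows that the inner sum in \eqref{extrap} equals $-\widehat\phi_{\bb+Z}(0)$. The left side is then $O(e^y)=O(R^{d/20})$. So $\Pi(y)\ll R^{b-5g-4+\eps}$ on this interval. By Lagrange interpolation, the same bound holds for all $y\ll\log R$.

We take $y=z-z(\bb)$. The terms of \eqref{goal} with bad part $\bb$ then contribute $O(e^zY(\bb)^{-1}R^{b-5g-4+\eps})$. By \eqref{badcount}, the sum of $Y(\bb)^{-1}$ over our range is $O(R^{\theta J+\eps})=O(R^{2g+2+\eps})$. The total is $O(e^zR^{b-3g})$, which is admissible in \eqref{goal}.

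\subsection{Large bad parts}
Now let $R^{\theta d}\le Y\ll R^{2d}$, so that $Y^{1/k}\ll R^{2J}$. We estimate the sum over $Z$ by Lemma \ref{global}. It then suffices to show that
\begin{equation}\label{largegoal}
 \sum_{Y(\bb)\asymp Y}|V_\bb|\ll YR^{b-2g-1+\eps}.
\end{equation}
Put $J_1=2J+2g+1$. By \eqref{badcount}, the $\bb$ with $|V_\bb|\le R^{b-J_1}$ contribute no more than this. We show that each remaining $\bb$ lies on a divisor whose degree is bounded in terms of $g$.

Fix disjoint pluricanonical divisors $\Delta_1,\Delta_2$ of equal degree, such that the spaces $U_j=H^0(L(-\Delta_j))$ have dimension $u$ with
\[ 0\le u-1-13(J_1+1)/\theta\le5g. \]
By \eqref{RR} we have $|U_j|\gg R^{u-1}$. So by \eqref{coset} there are $\gg R^{u-1-J_1}$ elements of $U_j$ that vanish on $\bb$. On the other hand, \eqref{sections} shows that only $O(R^um^{1-u})$ bounded non-zero $h\in U_j$ satisfy $\prod_v\|h\|_v\le1/m$. Hence there is $h_j\in U_j$ vanishing on $\bb$ with $\prod_v\|h_j\|_v\gg R^{-\theta/13}$.

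Regard $f=h_1h_2$ as a section of $L^2(-\Delta_1-\Delta_2)$. This bundle has degree $\mu=2(u+g-1)$, which is bounded in terms of $g$. We may assume that the $\Delta_j$ remain disjoint outside $S$, and that each disc in Section \ref{sub} avoids one of them. Locally, $f$ is then a bounded multiple of $h_1$ or of $h_2$. So $f$ vanishes on $\bb$, and $\prod_v\|f\|_v=1/m$ with $m^{3d}\ll Y^{1/2}$.

There are $O(R^{2u})$ possibilities for $f$, and $O(Y^{1/k+\eps})$ for the orders of magnitude of the local sizes of $\bb$. The product of the primes outside $S$ that occur in $\bb$ is $O(Y^{1/k})$. Multiplying the bounds of Lemma \ref{local}(b), we find that the number of remaining $\bb$ is
\[ \ll R^{2u+4J+\eps}\,Y^{1-1/(2\mu^2)}\ll YR^{-2g-1}, \]
since $Y\ge R^{\theta d}$ and $d$ is large in terms of $g$. As $|V_\bb|\ll R^b$, this proves \eqref{largegoal} and completes the proof of Proposition \ref{key}.

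\section{Upper bounds}\label{upper}

\begin{lem}\label{count}
Fix a line bundle $G$ of degree $0\le t<d/2$, and real numbers $r$ and $w$. Consider pairs consisting of a cell with $w(\cc)=w+O(1)$ and a subbundle isomorphic to $G$ with $\gamma=-r+O(1)$. Their number is
\[ \ll e^{3w+(n-2t)r-|\nu|^2}+e^{2w+2\sigma r+\eps(|w|+|r|)}. \]
The second term may be omitted if $r\le0$. It may be multiplied by $e^{-4gr}$ if the hypotheses of Proposition \ref{key} hold with $z=w+\sigma r-|\nu|^2$.
\end{lem}

\begin{proof}
By \eqref{numerics} we have $z(\zz)=z+O(1)$. Choose $\beta$ and $\phi_\zz$ to be majorants. By Lemmas \ref{ext} and \ref{global}, the number in question is
\[ \ll e^{z+2|\nu|^2-2br}\big(e^{2z}+|\Theta|\big). \]
If $t\le g-1$, then $\Theta$ may be replaced by $\Theta^{\rm reg}$, because $E$ is stable. Now apply \eqref{trivial} and Proposition \ref{key}.
\end{proof}

For stable $E$ we have $H^1(E)=0$ and $h^0(E)=n$. Put
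\[ \rho_0=w/n,\qquad \rho_1=w/(n-1). \]
By \eqref{degH0}, a cell with $w(\cc)=w+O(1)$ has a non-zero lattice vector $s\in H^0(E)$ of length $O(e^{\rho_0})$. The subbundle spanned by $s$ has $t\ge0$ and $\gamma\ge-\rho_0-O(1)$. If $w$ were very negative, then $\gamma$ would be positive, contradicting \eqref{numerics}. Hence $w(\cc)$ is bounded below.

Call a cell \emph{balanced} if every line subbundle over $\QQ$ of degree $t\ge0$ has $\gamma<0$.

\begin{lem}\label{moment}
The sum of $|H^0(E)|_{\rho_0}$ over all balanced cells with $w(\cc)=w+O(1)$ is $O(e^{4w})$.
\end{lem}

\begin{proof}
By the preceding remark, it suffices to count non-zero $s$ of length $O(e^{\rho_0})$. Let $G$ be the subbundle spanned by $s$, and put $r=-\gamma>0$ and $r'=\rho_0-r\ge-O(1)$. By \eqref{sections}, $G$ contains $O(e^{(t+1)r'})$ such sections. After division by $e^{4w}$, the two terms in Lemma \ref{count} therefore contribute
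\[ e^{-2tr-(n-t-1)r'}\qquad\text{and}\qquad e^{(4g-4-4t)r-(2n-t-1)r'+\eps w}. \]
By \eqref{numerics} we have $|\nu|^2\ll1+|w|$. So by the Mordell--Weil theorem, the number of choices for $G$ and the integer part of $r$ is bounded by a polynomial in $w$.

If $t=0$, then $G=\OO$, and the first expression has a bounded sum over $r$. If $t\ge1$, it is $O(e^{-2\rho_0})$.

Since $2n-t-1\ge d$, the second expression is $O(e^{-3\rho_0})$ when $t\ge g$ or $r'\ge4g\rho_0/d$. In the remaining case, \eqref{divheight} shows that $G$ is the class of an effective divisor of degree at most $g-1$ and height at most $(2g-2)r'+O(1)$. Thus $|\nu|^2\le c(g)r'+O(1)$, where $c(g)$ depends only on $g$. Proposition \ref{key} then applies for large $w$, and the extra factor $e^{-4gr}$ again gives $O(e^{-3\rho_0})$.
\end{proof}

Next we treat the unbalanced cells. This is where the last condition in the definition of $\mathcal T$ is needed.

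\begin{lem}\label{unbalanced}
Consider triples $(\cc,G,s)$, where $w(\cc)=w+O(1)$, the subbundle $G$ satisfies $t\ge0$, $\sigma\ge g$ and $\gamma\ge0$, and $s\in H^0(E)\setminus H^0(G)$ has bounded denominator and length $O(e^\rho)$. Their number is $O(e^{3w+n\rho-w/g})$.
\end{lem}

\begin{proof}
By \eqref{numerics} we have $\sigma\gamma+|\nu|^2\le w+O(1)$. So there are polynomially many choices for $G$ and the integer part of $\gamma$, and we fix them. Since $\gamma\ge0$, we have $|V|\ll1$. By Lemma \ref{ext} and \eqref{poisson}, each $\zz$ then arises from $O(e^{z+2|\nu|^2+2b\gamma})$ cells.

The image of $s$ in $H^0(F)$ is non-zero, which forces $\rho\ge\gamma-O(1)$. Put $\rho^*=\gamma+z/h^0(F)$, and suppose first that $\rho\le\rho^*$. By \eqref{sections} and Lemma \ref{global}, there are $O(e^{z+h^0(F)(\rho-\gamma)+\eps w})$ choices for this image together with $\zz$. Each image has $O(e^{h^0(G)(\rho+\gamma)})$ lifts $s$. Now $h^0(F)=d-t+1-g$ and $h^0(G)=t+1-g+h^1(G)$. The total is therefore
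\[ \ll\exp\big(2w+n\rho+(2g-2-\sigma)\gamma+h^1(G)(\rho+\gamma)+\eps w\big). \]

Since $\sigma\ge g$, we have $(2g-2-\sigma)\gamma\le(1-2/g)w+O(1)$. If $h^1(G)\ne0$, then $t\le2g-2$, so $\rho+\gamma\le6w/d+O(1)$, while $h^1(G)\le g$. This proves the bound for $\rho\le\rho^*$.

At $\rho=\rho^*$ the same bound holds even if we allow $s\in H^0(G)$, because there are only $O(e^{2z})$ zero schemes. The case $\rho>\rho^*$ now follows from \eqref{mink}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{boxes}(a)]
The height $x(P)$ is bounded below because $P\notin\sD$, and we have seen that $w(P)$ is bounded below.

Suppose that $\rho\le\rho_1$. We use Lemma \ref{count} with $G=\OO$ and $r=\rho$, so that $z=x+O(1)$. Its first term is $O(e^\kappa)$. For $\rho>0$, the ratio of the second term to $e^\kappa$ is $O(e^{2a\rho-x+\eps x})$, which is bounded if $x\ge4d\rho$. Otherwise we gain the factor $e^{-4g\rho}$. The condition $\rho\le\rho_1$ is equivalent to
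\begin{equation}\label{rangeA}
 2a\rho-x-4g\rho\le-3\rho,
\end{equation}
so the ratio is again bounded.

Suppose that $\rho>\rho_1$. By Lemma \ref{moment} and \eqref{mink}, the balanced cells contribute $O(e^{4w+n(\rho-\rho_0)})=O(e^\kappa)$. An unbalanced cell has a subbundle $G$ with $t\ge0$ and $\gamma\ge0$, and here $\sigma\ge g$ because $P\notin\mathcal T$. Lemma \ref{unbalanced} applies unless $s$ spans $G$. In that case $\rho\ll1$, hence $w\ll1$, and there are $O(1)$ such points.
\end{proof}

\section{The main term}

In this section we prove Proposition \ref{boxes}(b) and Theorem \ref{main}. By part (a), we may assume that $f$ and $\psi$ are non-negative and that $f$ depends on finitely many places.

\subsection{The range $\rho\le\rho_1$}\label{first}
We apply Section \ref{heart} with $G=\OO$, $r=\rho$ and $z=x$. If $x\ge4d\rho$, then \eqref{trivial} gives $\Theta=o(e^{2x})$. Otherwise Proposition \ref{key} and \eqref{rangeA} give $\Theta^{\rm reg}=o(e^{2x})$. Accordingly, $\xi$ will run over all vectors in the first case and over regular vectors in the second.

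Let $M$ be large, and let $S_M=S\cup\{p\le M\}$. Consider the points whose zero scheme is non-cyclic at some $p\notin S_M$, or has size greater than $Y_0$ at some $v\in S_M$. We bound their number as in Lemma \ref{count}, subtracting the asymptotic formulae for two sets $\mathcal Z$. By Lemmas \ref{local}(a) and \ref{global}, this number is
\[ \ll e^\kappa\big(M^{-1/2}+MY_0^{-1/2}+o(1)\big). \]
We may therefore assume that $f$ is a function on $\prod_{v\in S_M}X(\QQ_v)$ supported away from $\sD$, and count only points with cyclic zero schemes outside $S_M$.

For a cyclic scheme $Z$ outside $S_M$, let $V_Z\subset V$ be the module of $S_M$-integral sections that vanish on $Z$. It has index $|Z|$. Each of our points gives two pairs $(\pm\xi,Z)$ with $\xi\in V_Z^*$, and
\[ x(P)=\log|Z|+\sum_{v\in S_M}x_v(P). \]
Its weight in Proposition \ref{boxes}(b) has the form $\Phi(e^{2\rho}\xi,\log|Z|-x)$. Here $\Phi$ is a fixed continuous function of compact support on $\prod_{v\in S_M}V^*_{\QQ_v}\times\RR$, which includes the conditions $\xi\in\Omega_p$ for $p\in S_M$, and $e^{2\rho}$ acts at infinity.

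Let $N^\sharp$ be half the sum of this weight over \emph{all} cyclic $Z$ and all $\xi\in V_Z^*$. The Dirichlet series of these $Z$ is
\[ \prod_{p\notin S_M}\Big(1+\frac{\#\mathcal C(\FF_p)\,p^{-s}}{1-p^{1-s}}\Big), \]
and its residue at $s=2$ is $(1+O(M^{-1/2}))\prod_{p\in S_M}(1-p^{-1})$. Approximating $\Phi$ by sums of products, we obtain
\[ N^\sharp\sim e^\kappa\big(1+O(M^{-1/2})\big)\prod_{p\in S_M}\Big(1-\frac1p\Big)\cdot\frac12\iint\Phi(\xi,u)e^{3u}\dd\xi\dd u. \]

Recall that $-K_X=3\sD-a(\sD-\sH)$. By the definition of the local Tamagawa measures, the measure $e^{-3x_p}\dd\xi$ on $\Omega_p$ pushes forward to $(1-p^{-1})\tau_p$. At infinity, the measure $\frac12e^{-3x_\infty}\dd\xi$ pushes forward to $2e^{-2a\rho}\dd\rho\dd\tau_\infty$. Up to a factor $1+O(M^{-1/2})$, the limit of $e^{-\kappa}N^\sharp$ is therefore the one claimed in Proposition \ref{boxes}(b). Since $N^\sharp$ majorises our count, the upper bound follows on letting $M\to\infty$.

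For the lower bound, recall that the closure of a thin set in $X(\Ad)$ has measure zero, by \cite[Theorem 3.6.2]{Se}. So we may assume that $f$ vanishes on $\mathcal T$. Every pair $(\xi,Z)$ in $N^\sharp$ then lies over a point $P\notin\mathcal T$. We must show that few of them differ from the two pairs that belong to $P$.

Fix $P$ and $p\notin S_M$. Write $\xi=p^{-j}\xi_0$ with $\xi_0$ primitive at $p$, and let $p^l$ be the size of $Z$ at $p$. The local contribution of the pair to $\kappa$ is $(3l-aj)\log p$. Let $e$ be maximal such that $\xi_0$ lies on the curve modulo $p^e$. Then $j\le\min(l,e)$, there are $O(p^{l-j})$ choices for $Z$ at $p$, and
\begin{equation}\label{jump}
 3l-aj=(3-a)e+3(l-j)+(a-3)(e-j).
\end{equation}

Let $j_0$, $l_0$, $Z_0$ be the data at $p$ that belong to $P$ itself. If $Z_0$ is cyclic, then the integral pair is also a point of $X_1$, and $j_0=l_0=e$.

Suppose that $Z_0$ is not cyclic. Since the extension is locally free, the class of $p^{-j_0}\xi_0$ generates the Pontryagin dual of $\omega\Lambda|_{Z_0}$. Let $Z_1$ be the cyclic scheme of size $p^e$ defined by $\xi_0$. The union of $Z_0$ and $Z_1$ has reduction of degree at most $i+1$. So $V$ surjects onto the sections over this union, and we may compare annihilators there. It follows that $j_0>e$ and that $p^{j_0-e}\OO_{Z_0}$ is a quotient of $\OO_{Z_1}$. Hence $j_0\le l_0\le e+i(j_0-e)$, and so
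\begin{equation}\label{fanojump}
 (3-a)e-(3l_0-aj_0)\ge(a-3i)(j_0-e)\ge1.
\end{equation}
This is where the hypothesis $i<a/3$ enters.

Now let $(\xi,Z)$ be any pair over $P$ that does not belong to $P$. Let $\Delta\kappa$ be the sum over all $p\notin S_M$ of the differences between its local contributions and those of $P$. By \eqref{jump} and \eqref{fanojump}, we have $\Delta\kappa>0$, and the heights of $P$ differ from $(x,\rho)$ by $O(1+\Delta\kappa)$. Moreover, uniformly in $P$,
\[ \sum_{(\xi,Z)}e^{-\frac34\Delta\kappa}\ll M^{-1/4}. \]
Indeed, the sum over all pairs has the local factor $1+O(p^{-5/4})$ when $Z_0$ is cyclic, and $O(p^{-3/4})$ otherwise. We sort the points $P$ by their heights into unit boxes and apply Proposition \ref{boxes}(a). The superfluous pairs then number
\[ \ll M^{-1/4}\sum_{m\ge0}(m+1)e^{3m/4}e^{\kappa-m}\ll M^{-1/4}e^\kappa. \]
Letting $M\to\infty$ completes the proof in the range $\rho\le\rho_1$.

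\subsection{The range $\rho\ge\rho_1$}
By approximation, we may take $f$ to be the characteristic function of a product of finitely many compact open sets and a semialgebraic set. We may also take $\psi$ to be the characteristic function of a box in the coordinates $(w,\rho)$. Let $N(w,\rho)$ be the resulting count. Section \ref{first} evaluates $N(w,\rho_1)$, and $\kappa=3w+n\rho$. It therefore suffices to show that
\begin{equation}\label{scale}
 e^{-n\rho}N(w,\rho)=e^{-n\rho_1}N(w,\rho_1)+o(e^{3w})
\end{equation}
as $w\to\infty$, uniformly for $\rho\ge\rho_1$.

Each point has two lifts $\xi$, and each lift gives two sections $\pm s$ of a bundle $(E,\delta)$. Hence $4N(w,\rho)=\sum_\cc N_\cc(\rho)$, where $N_\cc(\rho)$ counts the relevant sections whose model lies in the cell $\cc$. The sum runs over the cells with $w(\cc)=w+O(1)$ whose bundle is not excluded by the definition of $\mathcal T$.

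By Lemma \ref{unbalanced}, the unbalanced cells contribute $o(e^\kappa)$. If the largest successive minimum of $H^0(E)$ exceeds $e^{(\rho_0+\rho_1)/2}$, then \eqref{mink} gives
\[ |H^0(E)|_\rho\ll e^{n(\rho-\rho_0)-(\rho_1-\rho_0)/2}\,|H^0(E)|_{\rho_0}. \]
Since $\rho_1-\rho_0\gg w$, Lemma \ref{moment} shows that these balanced cells also contribute $o(e^\kappa)$. The remaining cells satisfy
\begin{equation}\label{round}
 1\ll\lambda_1\le\lambda_n\le e^{(\rho_0+\rho_1)/2}.
\end{equation}

Fix such a cell. Recall from Section \ref{sub} that $w(P)$ is minus the degree of $\det R\Gamma(E)$ in the model provided by $s$. Outside $S$, this model is determined by the cell. The conditions on $s$ at the places in $S$, and at the places occurring in $f$, therefore split into $O(1)$ systems of the following shape: $s$ lies in a coset of a sublattice of bounded index, and in $e^\rho\mathcal A$. Here $\mathcal A$ is a bounded semialgebraic set of bounded complexity, and neither it nor the coset depends on $\rho$. The index is bounded because the sets $\Omega_p$ are compact and open, and $T$ is open among all triples $(E,\delta,s)$.

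At any other prime, the condition is that $s\bmod p$ is non-zero and has at most $i$ zeros. Equivalently, the map $s\wedge{}:W_E\to H^0(\Lambda A)$ has corank at most $i$ modulo $p$. In reduced bases, the relevant minors are forms in $s$ with coefficients $e^{O(w)}$. They have no common factor of positive degree, since the sections of the stable bundle $E$ with at least two zeros have codimension two. If one of these primes divides all their coefficients, then $N_\cc(\rho)=0$ for all $\rho$.

Otherwise, by \eqref{round} and Lemma \ref{sieve}, we may ignore the primes $p>\eta w$ for any fixed $\eta>0$, at the cost of $o(|H^0(E)|_\rho)$. The sections with a zero on $C$ lie on a hypersurface and are also negligible. Choose $\eta$ so small that the product of the primes $p\le\eta w$ is at most $e^{(\rho_1-\rho_0)/4}$. We count in each residue class by Davenport's lemma \cite{Da} and find that
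\[ N_\cc(\rho)=c_\cc\,e^{n\rho}+o(|H^0(E)|_\rho), \]
uniformly in $\cc$, with $c_\cc$ independent of $\rho$. By Lemma \ref{moment}, the errors add up to $o(e^\kappa)$. This proves \eqref{scale}, and hence Proposition \ref{boxes}.

\subsection{The endgame}
We have $\log H(P)=\kappa(P)+\vartheta(P)$ for a continuous function $\vartheta$ on $X(\Ad)$, and $\tau_H(X)=\int e^{-\vartheta}\dd\tau$. In the coordinates $(x,w)$,
\[ \kappa=(nx+2aw)/d,\qquad 2\dd x\dd\rho=(2/d)\dd x\dd w. \]
By Proposition \ref{boxes}(a), for any fixed $W\ge1$ there are only $O(WB)$ points $P\notin\mathcal T$ with $H(P)\le B$ and $\min(x(P),w(P))\le W$. For the other points, we approximate $\vartheta$ by step functions and integrate Proposition \ref{boxes}(b) over $(x,\rho)$, with $\psi$ of small support. The count is then asymptotic to
\[ \int_{X(\Ad)}\ \iint\limits_{\substack{x,w\ge0\\ \kappa\le\log B-\vartheta}}e^\kappa\,\frac2d\dd x\dd w\dd\tau\sim\frac2d\cdot\frac dn\cdot\frac d{2a}\,\tau_H(X)\,B\log B. \]
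This is Theorem \ref{main}.

\section{The geometry and the leading constant}\label{geometry}

\subsection{The exceptional set}
The first two conditions in the definition of $\mathcal T$ describe a proper closed subset of $X$. Now let $1\le\sigma\le g-1$ with $\sigma\equiv d\bmod2$. Consider the triples $(E,s,G)$ with $(E,s)\in X$, with $E$ stable, and with $G$ a line subbundle of degree $(d-\sigma)/2$. To obtain one, we choose first $G$, then an extension class, and then a section. So these triples form a geometrically irreducible variety of dimension
\[ g+(\sigma+g-2)+(n-1)=\dim X-(g-1-\sigma). \]
For $\sigma<g-1$, this variety does not dominate $X$. For $\sigma=g-1$, it is generically finite of degree $2^g$ over $X$, because a general stable bundle has exactly $2^g$ such subbundles \cite{Ox}. Hence $\mathcal T$ is thin.

\subsection{Peyre's constant}
The variety $X$ is rational over $\QQ$, and Galois acts trivially on its geometric Picard group. So Peyre's prediction \cite{Pe2} is $\alpha(X)\tau_H(X)B\log B$.

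The divisor $\sD$ is exceptional on $X_1$. A positive multiple of $d\sH-(d-2)\sD$ is the pull-back of an ample class under the rational map from $X$ to the moduli space of semistable bundles \cite{Th}, and this map has fibres of positive dimension. Both classes are thus pseudoeffective and not big, so they span the pseudoeffective cone. Their heights are $x$ and $2w$. The lattice dual to $\Pic X$ has coordinates $(x,2\rho)$, and therefore
\[ \alpha(X)=\frac2d\int_0^\infty\!\!\int_0^\infty e^{-(nx+2aw)/d}\dd x\dd w=\frac d{(d+g-1)(d-2g+2)}. \]
This agrees with Theorem \ref{main}.

Finally, $\tau_H(X)=\tau_\infty\prod_p(1-p^{-1})^2\tau_p$. For the blow-up $X_1$, the Euler factor at a prime of good reduction is
\[ \Big(1-\frac1p\Big)^2\frac{\#X_1(\FF_p)}{p^{a-1}}=\Big(1-\frac1p\Big)\Big(1-\frac1{p^a}+\#C(\FF_p)\Big(\frac1{p^2}-\frac1{p^{a-1}}\Big)\Big). \]

\end{document}
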